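\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath, amsfonts, amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\title{Dimension-free stability of Euclidean convolution inequalities and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a stability version of the entropic inequality attached by Cordero-Erausquin and Ledoux to a frame of three vectors of $\R^2$, and of its dual, the sharp Young inequality. The deficit dominates the squared Hellinger distance to the Gaussian extremals. The constant does not depend on the dimension and has the optimal order in the exponents, over their whole range. We obtain likewise a dimension-free stability estimate of optimal order for Shannon's inequality, with no assumption besides finite entropy, and a dimension-free estimate for Nelson's hypercontractivity.
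\end{abstract}

\maketitle

\section{Introduction}

Young's convolution inequality with its best constant, due to Beckner~\cite{Be} and to Brascamp and Lieb~\cite{BL}, has an entropic counterpart through the duality of Carlen and Cordero-Erausquin~\cite{CC}. Cordero-Erausquin and Ledoux~\cite{CL} traced both inequalities back to a decomposition of the identity of $\R^2$ by three vectors. They described the cases of equality, and recovered Shannon's inequality, hypercontractivity and the logarithmic Sobolev inequality as particular or limiting cases. Our aim is a quantitative form of their theorem which is uniform in the dimension and keeps its strength in these limits.

Let us fix some notation. The entropy of a random vector $X$ with Lebesgue density $f$ is $S(X)=\int f\log f$, and it is called finite when $f\log f$ is integrable. The measure $\mu_n$ is either the Lebesgue measure or the standard Gaussian measure $\gamma_n$ on $\R^n$. For $z=(x,y)\in\R^n\times\R^n$ and a unit vector $u=(\alpha,\beta)\in\R^2$, we write
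$$z^u=\alpha x+\beta y\in\R^n .$$
If $G$ is a measure on $\R^{2n}$, then $G^u$ is its image under $z\mapsto z^u$.

Let $p_1,p_2,p_3>1$ be such that $\frac1{p_1}+\frac1{p_2}+\frac1{p_3}=2$, and set $c_i=\frac1{p_i}$. It is shown in~\cite{CL} that there are unit vectors $u_1,u_2,u_3\in\R^2$, unique up to signs and isometries, such that
\be\label{frame}
\sum_{i=1}^3c_i\,u_i\otimes u_i=\id_{\R^2},\qquad\textrm{and then}\qquad (u_i\cdot u_j)^2=\frac{(1-c_i)(1-c_j)}{c_i\,c_j}\quad(i\ne j).
\ee
The main theorem of~\cite{CL}, in its $n$-dimensional form, asserts that the deficit
$$\delta(Z)=S(Z)-\sum_{i=1}^3c_i\,S(Z^{u_i})$$
of a random vector $Z=(X,Y)\in\R^{2n}$ is nonnegative. By~\eqref{frame}, the deficit is unchanged if entropies are taken with respect to the Gaussian measure. It vanishes exactly when the law of $Z$ belongs to
$$\G=\big\{\N(m_1,\Sigma)\otimes\N(m_2,\Sigma)\ ;\ m_1,m_2\in\R^n,\ \Sigma>0\big\}.$$
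We measure closeness by the Hellinger distance, $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2\le2$, and put
$$d(Z)=\inf_{G\in\G}H\big(\mathrm{Law}(Z),G\big).$$

The stability of Young's inequality was first obtained by Christ, qualitatively in~\cite{C1} and with the optimal power, for a range of exponents, in~\cite{C2}. Bennett and Christ~\cite{BC} extended this to Brascamp-Lieb inequalities with exponents below $2$. The closest result to ours is due to Ammari~\cite{A} (see also~\cite{AF}): for every extremizable Brascamp-Lieb datum, the deficit of the integral inequality controls the squared Hellinger distance to the extremizers. The constant there depends on the datum, which in our case means on $n$ and on the $p_i$'s.

Much less is known for Shannon's inequality. The quantitative estimates of~\cite{BBN,JB,CFP,EM} require a Poincar\'e inequality or a log-concavity assumption, and stability in relative entropy or in Wasserstein distance fails in general~\cite{CFP}. Without such assumptions, El Fartass, Gavalakis and Kontoyiannis~\cite{EGK} recently proved qualitative stability in $L^1$, in a fixed dimension and for equal weights.

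Here is our main result.

\begin{theo}\label{main}
There is a numerical constant $\kappa>0$ with the following property. Let $n\ge1$, let $p_i$ and $u_i$ be as above, and set
$$\sigma=\min_{1\le i\le3}\Big(1-\frac1{p_i}\Big).$$
For every random vector $Z\in\R^{2n}$ such that $Z$ and the $Z^{u_i}$ have finite entropy,
\be\label{ent}
\sum_{i=1}^3\frac1{p_i}\,S(Z^{u_i})+\kappa\,\sigma\,d(Z)^2\le S(Z).
\ee
For all probability densities $f_1,f_2,f_3$ with respect to $\mu_n$,
\be\label{int}
\int_{\R^{2n}}\prod_{i=1}^3f_i(z^{u_i})^{1/p_i}\,d\mu_{2n}(z)\le\exp\Big(-\kappa\,\sigma\inf_{G\in\G}\sum_{i=1}^3H^2(f_i\,\mu_n,G^{u_i})\Big).
\ee
The dependence on $n$ and on the exponents is optimal: for each $n$ and each triple $(p_1,p_2,p_3)$, both inequalities fail if $\kappa$ is replaced by a number larger than $4$.
\end{theo}

For fixed $n$ and $p_i$, an inequality of the form~\eqref{int} is contained in~\cite{A}. What is new is the constant, and it is this constant which gives access to the limiting cases. The proof uses no compactness, so a value of $\kappa$ could be extracted from it, but we have not looked for the best one. As in~\cite{A}, we deal with nonnegative functions; the phases of complex near-extremizers are not discussed.

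The proof observes $Z$ through Gaussian noise, which is Eldan's stochastic localization~\cite{E}. Several ideas are borrowed. Writing a deficit as an integral of estimation errors goes back to Verd\'u and Guo~\cite{VG}, and Hermite expansions are a classical tool for Fisher information inequalities~\cite{CS,JB}. Eldan and Mikulincer~\cite{EM} and Eldan, Lehec and Shenfeld~\cite{ELS} showed that a small deficit forces conditional covariances to concentrate. Controlling the variance of a test function along the localization is also standard, see~\cite{CE}. Our starting point is a symmetry of the deficit (Lemma~\ref{identities}(i)) which allows us to condition on one coordinate of $Z$ at no cost.

In \S2 we show that two non-orthogonal directions of $\R^2$ already force $Z$ to be nearly Gaussian, and we deduce Theorem~\ref{main}. Young's inequality is treated in \S3, Shannon's inequality in \S4 and hypercontractivity in \S5.

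\medskip

\section{Two directions of $\R^2$}

Throughout, $\|\cdot\|$ is the Hilbert-Schmidt norm, $\Gamma$ is a standard Gaussian vector independent of everything else, and $I(\cdot\,;\cdot)$ is the mutual information. For $\psi$ with values in a Hilbert space, $\Var\psi=\E|\psi-\E\psi|^2$.

We begin with standard facts from filtering theory~\cite{LS}. Let $V$ be a bounded random vector, $B$ an independent Brownian motion, and $(\F_t)$ the filtration of $\zeta_t=tV+B_t$. The law of $V$ given $\F_t$ is its initial law reweighted by $\exp(x\cdot\zeta_t-t|x|^2/2)$. Hence $a_t=\E[V|\F_t]$ is a smooth function of $\zeta_t$, with Jacobian $A_t=\Cov(V|\F_t)$. The process $W_t=\zeta_t-\int_0^ta_s\,ds$ is an $(\F_t)$-Brownian motion. If $\psi$ is bounded, with values in a separable Hilbert space, and $(\psi,V)$ is independent of $B$, then
\be\label{filter}
d\,\E[\psi|\F_t]=\Cov(\psi,V|\F_t)\,dW_t .
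\ee
Since $V$ is $\F_\infty$-measurable, this gives
\be\label{repr}
V-a_t=\int_t^\infty A_s\,dW_s,\qquad\E A_t=\int_t^\infty\E A_s^2\,ds\le\frac1t\,\id ,
\ee
where the last bound comes from comparing $a_t$ with the estimator $\zeta_t/t$. Moreover~\cite{GSV},
\be\label{immse}
\frac12\int_0^T\E|V-a_t|^2\,dt=S(T^{-1/2}\Gamma)-S(V+T^{-1/2}\Gamma),
\ee
and $S(V+T^{-1/2}\Gamma)\to S(V)$ as $T\to\infty$ when $S(V)$ is finite. We also use these facts conditionally on additional variables independent of $B$.

Call $Z\in\R^{2n}$ \emph{regular} if it is bounded and has finite entropy. All the $Z^u$ then have finite entropy, by subadditivity. From now on $\zeta_t=tZ+B_t$, with filtration $(\F_t)$, and $a_t=\E[Z|\F_t]$. For a unit vector $u\in\R^2$, let $\bar u$ be its rotation by $\pi/2$, and let $\F_{u,t}$ be the $\sigma$-field generated by $Z^u$ and $(\zeta_s^{\bar u})_{s\le t}$. Set
$$w_{u,t}=\E[Z^u|\zeta^u_t],\qquad b_{u,t}=\E[Z^{\bar u}|\F_{u,t}],\qquad A_{u,t}=\Cov(Z^{\bar u}|\F_{u,t}),\qquad N_{u,t}=\E[A_{u,t}|Z^u].$$
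Note that $0\le N_{u,t}\le\id/t$ by~\eqref{repr}. The part of the deficit carried by the direction $u$ is
$$J_u=\frac12\int_0^\infty\E|a_t^u-w_{u,t}|^2\,dt .$$

\begin{lem}\label{identities}
Let $Z=(X,Y)$ be regular.
\begin{enumerate}
\item[(i)] For every unit vector $u$, $\ J_u=\frac12\int_0^\infty\E|a_t^{\bar u}-b_{u,t}|^2\,dt$.
\item[(ii)] If $\sum_i c_i\,u_i\otimes u_i=\id_{\R^2}$ with unit vectors $u_i$ and $c_i>0$, then $\sum_i c_iJ_{u_i}=S(Z)-\sum_i c_iS(Z^{u_i})$.
\item[(iii)] If $X$ and $Y$ are independent and $u=(\alpha,\beta)$, then $J_u=\alpha^2S(X)+\beta^2S(Y)-S(Z^u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k(s,r)=\E\|\Cov(Z^u,Z^{\bar u}\,|\,\zeta^u_s,\zeta^{\bar u}_r)\|^2$. The martingale $r\mapsto\E[Z^u|\zeta^u_s,\zeta^{\bar u}_r]$ goes from $w_{u,s}$ at $r=0$ to $a_s^u$ at $r=s$. The martingale $s\mapsto\E[Z^{\bar u}|\zeta^u_s,\zeta^{\bar u}_r]$ goes from $a_r^{\bar u}$ at $s=r$ to $b_{u,r}$ at $s=\infty$. By~\eqref{filter},
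$$\E|a_s^u-w_{u,s}|^2=\int_0^sk(s,r)\,dr,\qquad\E|a_r^{\bar u}-b_{u,r}|^2=\int_r^\infty k(s,r)\,ds,$$
and (i) follows from Fubini's theorem.

Next, $\E|a_t^u-w_{u,t}|^2=\E|Z^u-w_{u,t}|^2-\E|Z^u-a_t^u|^2$. In case (ii) we have $\sum_i c_i|Z^{u_i}-a_t^{u_i}|^2=|Z-a_t|^2$. In case (iii), $X$ and $Y$ remain independent given $\F_t$, so $\E|Z^u-a_t^u|^2$ is the average, with weights $\alpha^2$ and $\beta^2$, of the separate estimation errors of $X$ and $Y$. In both cases we integrate over $[0,T]$ using~\eqref{immse}. The terms $S(T^{-1/2}\Gamma)$ cancel, because $\sum_i c_i=2$ and $\alpha^2+\beta^2=1$, and we let $T\to\infty$.
\end{proof}

The quantities $\delta(Z)$ and $d(Z)$ are invariant under $(X,Y)\mapsto(KX,KY)$ for $K\in GL_n(\R)$. We use this freedom to adapt the noise to $Z$.

\begin{lem}\label{normal}
Let $Z=(X,Y)$ be regular and $u$ a unit vector. There exists $K\in GL_n(\R)$ such that the vector $(KX,KY)$ satisfies
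\be\label{norm}
\E A_{u,1}=\tfrac12\,\id .
\ee
\end{lem}

\begin{proof}
We may take $u=(1,0)$. Consider
$$F(K)=I(Y;KY+\Gamma\,|\,X)-\tfrac12\log|\det K| .$$
Let $s_j$ be the singular values of $K$, and $P$ the orthogonal projection onto the span of the right singular vectors with $s_j\ge1$. Keeping only the corresponding components of $KY+\Gamma$ gives
$$I(Y;KY+\Gamma\,|\,X)\ge\sum_j\log_+s_j-S(PY|X)-\tfrac n2\log(2\pi e),$$
where $S(PY|X)=S(X,PY)-S(X)$, entropies being computed on the relevant subspaces. By subadditivity, $S(PY|X)\le S(Z)-S(X)-S(Y-PY)$. This is bounded above uniformly in $P$, since $Y$ is bounded. Hence $F(K)\ge\frac12\sum_j|\log s_j|-C(Z)$, and $F$ attains its minimum.

By~\cite{PV}, applied given $X$, the gradient in $K$ of the mutual information above is $KM$, where $M=\E\Cov(Y|X,KY+\Gamma)$. At the minimum we thus have $KM=\frac12(K^\ast)^{-1}$, that is, $KMK^\ast=\frac12\id$.
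\end{proof}

All our results rest on the next statement.

\begin{prop}\label{two}
There is a numerical constant $C$ such that the following holds. Let $u,v\in\R^2$ be unit vectors with $0<(u\cdot v)^2\le\frac12$, and let $Z\in\R^{2n}$ be regular and satisfy~\eqref{norm}. Then
$$(u\cdot v)^2\,d(Z)^2\le C\,(J_u+J_v).$$
\end{prop}

\begin{proof}
Put $\rho=(u\cdot v)^2$ and $\eta=(J_u+J_v)/\rho$. We write $\lesssim$ for an inequality up to a numerical factor, and $C$ for numerical constants. We must prove that $d(Z)^2\lesssim\eta$, and since $d(Z)^2\le2$ we may assume that $\eta$ is smaller than any given numerical constant. The letter $e$ stands for $u$ or $v$. For a path of matrices, let
$$\|F\|_\ast^2=\int_0^\infty t\,\|F_t\|^2\,dt .$$
The least eigenvalue of $\bar u\otimes\bar u+\bar v\otimes\bar v$ is $1-\sqrt\rho\ge\frac14$, so
\be\label{trans}
|z|^2\le4\big(|z^{\bar u}|^2+|z^{\bar v}|^2\big),\qquad z\in\R^{2n}.
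\ee

\medskip\noindent\emph{Step 1. Concentration of the conditional covariances.} We claim that
\be\label{step1}
\E\|A_u-N_u\|_\ast^2+\E\|A_v-N_v\|_\ast^2+\E\|N_u-N_v\|_\ast^2\lesssim\eta .
\ee
Write $X=Z^u$ and $v=\alpha u+\beta\bar u$, so that $\alpha^2=\rho\le\frac12\le\beta^2$. Consider
$$R_t=\alpha\,w_{u,t}+\beta\,b_{u,t}-w_{v,t}.$$
Since $\alpha a_t^u+\beta a_t^{\bar u}-a_t^v=0$, the definition of $J$ and Lemma~\ref{identities}(i) give
\be\label{R}
\int_0^\infty\E|R_t|^2\,dt\lesssim J_u+J_v=\rho\,\eta .
\ee

Fix $t>0$. Given $Z$, the three terms of $R_t$ are functions of $B^u_t$, of $B^{\bar u}_t$ and of $B^v_t=\alpha B^u_t+\beta B^{\bar u}_t$ respectively. We expand them in Hermite polynomials of $B_t$. By Gaussian integration by parts, the parts of degree one of $w_{e,t}$ and $b_{u,t}$ are $M_{e,t}B^e_t$ and $\widetilde M_tB_t^{\bar u}$, where
$$M_{e,t}=\E\big[\Cov(Z^e|\zeta^e_t)\,\big|\,Z^e\big],\qquad\widetilde M_t=\E[A_{u,t}|Z].$$
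The part of degree one of $R_t$ therefore yields
$$t\,\alpha^2\,\E\|M_{u,t}-M_{v,t}\|^2+t\,\beta^2\,\E\|\widetilde M_t-M_{v,t}\|^2\le\E|R_t|^2 .$$
Now $M_{u,t}$ is a function of $X$ and $N_{u,t}=\E[\widetilde M_t|X]$. By Jensen's inequality,
\be\label{deg1}
\rho\,t\,\E\|M_{u,t}-M_{v,t}\|^2+\rho\,t\,\E\|M_{u,t}-N_{u,t}\|^2\lesssim\E|R_t|^2 .
\ee

Let $r_1,r_2,r_3$ be the $L^2$ norms of the parts of degree at least two of $\alpha w_{u,t}$, $\beta b_{u,t}$ and $w_{v,t}$. The first two parts are orthogonal. By Mehler's formula, their correlations with the third are at most $\alpha^2$ and $\beta^2$ in absolute value. Thus
$$\E|R_t|^2\ge r_1^2+r_2^2+r_3^2-2(\alpha^2r_1+\beta^2r_2)\,r_3\ge r_1^2+r_2^2-(\alpha^2r_1+\beta^2r_2)^2\ge\beta^2r_1^2\ge\tfrac12r_1^2 .$$
Together with~\eqref{deg1}, this shows that
$$\E\big|\alpha w_{u,t}-\alpha\,\E[w_{u,t}|X]-\alpha N_{u,t}B^u_t\big|^2\lesssim\E|R_t|^2 .$$

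For the rest of this step we drop the subscript $u$ from $b$, $A$ and $N$. Going back to the definition of $R_t$, we have obtained
$$\E\Var\big(\beta b_t+\alpha N_tB^u_t\,\big|\,X,\zeta^v_t\big)\lesssim\E|R_t|^2 .$$
Given $X$, knowing $\zeta_t^v$ amounts to knowing
$$\hat\zeta=\beta(\zeta^v_t-\alpha tX)=\beta^2\zeta^{\bar u}_t+\alpha\beta B^u_t,$$
and we have $\beta b_t+\alpha N_tB^u_t=\beta(b_t-N_t\zeta^{\bar u}_t)+\beta^{-1}N_t\hat\zeta$. Moreover, $\zeta^{\bar u}_{\beta^2t}-\beta^2\zeta^{\bar u}_t$ is a centered Gaussian vector with covariance $\alpha^2\beta^2t\,\id$, independent of $(Z,\zeta^{\bar u}_t)$. So $(X,\zeta^{\bar u}_t,\hat\zeta)$ has the same law as $(X,\zeta^{\bar u}_t,\zeta^{\bar u}_{\beta^2t})$, and
$$\E\Var\big(b_t-N_t\zeta^{\bar u}_t\,\big|\,\F_{u,\beta^2t}\big)\lesssim\E|R_t|^2 .$$

The left-hand side can be computed. For $s\le t$,
$$\E[b_t-N_t\zeta_t^{\bar u}\,|\,\F_{u,s}]=b_s-N_t\big(\zeta_s^{\bar u}+(t-s)b_s\big).$$
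By~\eqref{filter}, this martingale has differential $\big((\id-(t-s)N_t)A_s-N_t\big)dW_s$, where $W$ is the Brownian motion associated with $(\F_{u,s})$. Subtracting from the integrand its conditional mean given $X$ decreases its $L^2$ norm, and leaves $(\id-(t-s)N_t)(A_s-N_s)$. For $s\ge\beta^2t$ we have $0\le(t-s)N_t\le\rho\,\id\le\frac12\id$. Hence
$$\int_{\beta^2t}^t\E\|A_s-N_s\|^2\,ds\lesssim\E|R_t|^2 .$$
We integrate in $t$. Each $s$ is covered by an interval of values of $t$ of length $s\rho/(1-\rho)\ge s\rho$, so~\eqref{R} gives $\E\|A_u-N_u\|_\ast^2\lesssim\eta$. Integrating~\eqref{deg1} gives $\E\|M_u-M_v\|_\ast^2+\E\|M_u-N_u\|_\ast^2\lesssim\eta$. We have not used~\eqref{norm}, so $u$ and $v$ can be exchanged, and~\eqref{step1} follows.

\medskip\noindent\emph{Step 2. A variance inequality.} Let $\psi$ be a function of $Z$ with values in the unit ball of a separable Hilbert space. Then, for $0<T\le\infty$,
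\be\label{step2}
\Var\big(\E[\psi|\F_T]\big)\le8\sum_{e=u,v}\E\Var\big(\E[\psi|\F_{e,T}]\,\big|\,Z^e\big)+16\,\eta .
\ee
To see this, let $\chi_{e,t}=\Cov(\psi,Z^{\bar e}|\F_{e,t})$. The process $B^e$ is independent of $(Z,B^{\bar e})$, and it generates with $\F_{e,t}$ a $\sigma$-field containing $\F_t$. Therefore
$$\Cov(\psi,Z^{\bar e}|\F_t)=\E[\chi_{e,t}|\F_t]+\E\big[\psi\otimes(b_{e,t}-a_t^{\bar e})\,\big|\,\F_t\big].$$
As $|\psi|\le1$, we deduce from~\eqref{trans} that
$$\E\|\Cov(\psi,Z|\F_t)\|^2\le8\sum_{e=u,v}\big(\E\|\chi_{e,t}\|^2+\E|b_{e,t}-a_t^{\bar e}|^2\big).$$
Integration over $[0,T]$ gives~\eqref{step2}, by~\eqref{filter} and Lemma~\ref{identities}(i).

We shall apply~\eqref{step2} with the following classical embedding. On a separable Hilbert space, the kernel $\exp(-|x-y|^2)$ is positive definite. So there is a continuous map $\Phi$ into the unit sphere of another separable Hilbert space with $|\Phi(x)-\Phi(y)|^2=2-2\exp(-|x-y|^2)$, and then
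\be\label{Phi}
1\wedge|x-y|^2\le|\Phi(x)-\Phi(y)|^2\le2\,(1\wedge|x-y|^2).
\ee

\medskip\noindent\emph{Step 3. The covariance.} We show that there is a deterministic matrix $\Sigma$ with $\frac12\id\le\Sigma\le2\,\id$ such that, for $e=u,v$,
\be\label{step3}
\E[1\wedge U_e]\lesssim\eta,\quad\textrm{where}\quad U_e=\E\big[\|A_e-\Sigma_\bullet\|_\ast^2\,\big|\,Z^e\big]\quad\textrm{and}\quad\Sigma_t=(\Sigma^{-1}+t\,\id)^{-1}.
\ee

Write $N(x)$ for the path $N_u$ when $X=x$, and $V(x)=\E[\|A_u-N_u\|_\ast^2\,|\,X=x]$. Apply~\eqref{step2} with $T=\infty$ and $\psi=\Phi(N_u)$, where the paths are restricted to $[0,L]$ and seen in $L^2([0,L],t\,dt)$. The term $e=u$ vanishes. The term $e=v$ is at most $\E|\Phi(N_u)-\Phi(N_v)|^2\lesssim\eta$, by~\eqref{step1}. Hence $\Var\psi\lesssim\eta$. Letting $L\to\infty$, we get
$$\E\big[1\wedge\|N(X)-N(X')\|_\ast^2\big]\lesssim\eta$$
for an independent copy $X'$ of $X$. Since also $\E V(X)\lesssim\eta$, we can fix $x_0$ such that
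\be\label{x0}
V(x_0)+\E\big[1\wedge\|N(X)-N(x_0)\|_\ast^2\big]\lesssim\eta .
\ee

By~\eqref{repr}, for each $x$ the path $N=N(x)$ satisfies
\be\label{riccati}
N_t'=-N_t^2-D_t,\qquad D_t=\E[(A_{u,t}-N_t)^2\,|\,X=x]\ge0,\qquad\int_0^\infty t\Tr D_t\,dt=V(x).
\ee
In particular $\|N_1-N_t\|_\op\le\frac1{16}+V(x)$ for $1\le t\le\frac{17}{16}$. Averaging over these $t$, and using that $0\le N_1\le\id$, we find
$$\|N_1(x)-N_1(x_0)\|_\op\le\tfrac18+V(x)+V(x_0)+4\big(1\wedge\|N(x)-N(x_0)\|_\ast\big).$$
The normalization~\eqref{norm} reads $\E N_1(X)=\frac12\id$. Hence $\|\frac12\id-N_1(x_0)\|_\op\le\frac18+C\sqrt\eta\le\frac16$. Define $\Sigma$ by $\Sigma_1=N_1(x_0)$. Then $\frac12\id\le\Sigma\le2\,\id$, and
\be\label{Sigma}
\Sigma_t'=-\Sigma_t^2,\qquad\frac1{2(1+t)}\,\id\le\Sigma_t\le\frac2{1+t}\,\id .
\ee

Now take $x=x_0$, and set $\Delta_t=N_t-\Sigma_t$ and $Q_t=D_t+\Delta_t^2\ge0$. By~\eqref{riccati}, $\Delta_t'=-\Sigma_t\Delta_t-\Delta_t\Sigma_t-Q_t$, that is,
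$$(\Sigma_t^{-1}\Delta_t\Sigma_t^{-1})'=-\Sigma_t^{-1}Q_t\Sigma_t^{-1}.$$
Since $\Delta_1=0$, it follows that
$$\|\Delta_t\|\lesssim\frac1{(1+t)^2}\,\Big|\int_1^t(1+s)^2\Tr Q_s\,ds\Big| .$$
For $L\ge1$, let $g(L)=\int_{1/L}^Ls\Tr Q_s\,ds$. Treating $t\le1$ and $t\ge1$ separately, and using Fubini's theorem for the second bound, we obtain
$$\sup_{1/L\le t\le L}t\,\|\Delta_t\|\lesssim g(L),\qquad\int_{1/L}^L\|\Delta_t\|\,dt\lesssim g(L).$$
As $\Tr Q_t=\Tr D_t+\|\Delta_t\|^2$, this yields $g(L)\le V(x_0)+Cg(L)^2$. The function $g$ is continuous, $g(1)=0$, and we may assume that $4CV(x_0)<1$. Therefore $g(L)\le2V(x_0)$ for all $L$, and $\|N(x_0)-\Sigma_\bullet\|_\ast^2\lesssim\eta$.

Finally,
$$U_e\lesssim\E\big[\|A_e-N_e\|_\ast^2\,\big|\,Z^e\big]+\|N_e-N_u\|_\ast^2+\|N_u-N(x_0)\|_\ast^2+\|N(x_0)-\Sigma_\bullet\|_\ast^2,$$
so~\eqref{step3} follows from~\eqref{step1} and~\eqref{x0}.

\medskip\noindent\emph{Step 4. The mean.} Let $\Sigma_t$ act on both components of $\R^n\times\R^n$. We show that there is a deterministic $\xi_0\in\R^{2n}$ such that
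\be\label{step4}
\E\Big[1\wedge\int_0^\infty\big|a_t-\Sigma_t(\zeta_t+\xi_0)\big|^2\,dt\Big]\lesssim\eta .
\ee

Fix $e$, let $W$ be the Brownian motion associated with $(\F_{e,t})$, and put $m_t=\Sigma_t^{-1}b_{e,t}-\zeta_t^{\bar e}$. By~\eqref{filter}, $dm_t=\Sigma_t^{-1}(A_{e,t}-\Sigma_t)\,dW_t$. It\^o's isometry, \eqref{Sigma} and Fubini's theorem give
$$\E\Big[|m_2-m_1|^2+\int_0^\infty\frac{|m_t-m_1|^2}{(1+t)^2}\,dt\ \Big|\ Z^e\Big]\lesssim U_e .$$
The vector $m_1$ is a function of $(Z^e,\zeta_1^{\bar e})$. Let $m_1'$ be the same function of $(Z^e,\zeta_2^{\bar e}-\zeta_1^{\bar e})$. Given $Z$, the vectors $m_1$ and $m_1'$ are independent with the same law, and $(m_1',m_2)$ has the law of $(m_1,m_2)$. So $\xi_e=\E[m_1|Z]$ satisfies
$$\E\big[|m_1-\xi_e|^2\,\big|\,Z^e\big]=\tfrac12\,\E\big[|m_1-m_1'|^2\,\big|\,Z^e\big]\le2\,\E\big[|m_2-m_1|^2\,\big|\,Z^e\big]\lesssim U_e .$$
Since $b_{e,t}-\Sigma_t(\zeta^{\bar e}_t+\xi_e)=\Sigma_t(m_t-\xi_e)$, we deduce that
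$$\E\Big[\int_0^\infty\big|b_{e,t}-\Sigma_t(\zeta_t^{\bar e}+\xi_e)\big|^2\,dt\ \Big|\ Z^e\Big]\lesssim U_e .$$
Let $\xi\in\R^{2n}$ be the function of $Z$ determined by $\xi^{\bar u}=\xi_u$ and $\xi^{\bar v}=\xi_v$. By~\eqref{step3}, Lemma~\ref{identities}(i) and~\eqref{trans},
\be\label{xi}
\E\Big[1\wedge\int_0^\infty\big|a_t-\Sigma_t(\zeta_t+\xi)\big|^2\,dt\Big]\lesssim\eta .
\ee

It remains to see that $\xi$ is nearly constant. We use Step 2 with $\psi=\Phi(\xi)$. By~\eqref{repr},
$$Z^{\bar e}-b_{e,t}=\int_t^\infty\Sigma_s\,dW_s+\int_t^\infty(A_{e,s}-\Sigma_s)\,dW_s .$$
The first integral is independent of $\F_{e,t}$ and has covariance $\Sigma_t\le2\,\id$. Applying Bessel's inequality to it, and the bound $|\psi|\le1$ to the second integral, we get
$$\|\chi_{e,t}\|^2\le4\Var(\psi|\F_{e,t})+2\,\E\Big[\int_t^\infty\|A_{e,s}-\Sigma_s\|^2\,ds\ \Big|\ \F_{e,t}\Big].$$
We integrate over $[0,T]$, given $Z^e$. The resulting left-hand side is a variance which is at most $1$, so
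$$\Var\big(\E[\psi|\F_{e,T}]\,\big|\,Z^e\big)\le4T\Var(\psi|Z^e)+2\,(1\wedge U_e).$$
Hence~\eqref{step2} and~\eqref{step3} give $\Var(\E[\psi|\F_T])\le64\,T\Var\psi+C\eta$. For $T=\frac1{128}$, this implies
$$\Var\psi\le2\,\E\Var(\psi|\F_T)+C\eta .$$
The vector $\hat\xi=\frac1T\int_0^T(\Sigma_t^{-1}a_t-\zeta_t)\,dt$ is $\F_T$-measurable, and $\E[1\wedge|\hat\xi-\xi|^2]\lesssim\eta$ by~\eqref{xi}. Thus $\E\Var(\psi|\F_T)\le\E|\Phi(\xi)-\Phi(\hat\xi)|^2\lesssim\eta$, and $\Var\psi\lesssim\eta$. By~\eqref{Phi}, there is $\xi_0$ with $\E[1\wedge|\xi-\xi_0|^2]\lesssim\eta$. Since $\int_0^\infty\|\Sigma_t\|_\op^2\,dt\le4$, the bound~\eqref{step4} follows from~\eqref{xi}.

\medskip\noindent\emph{Step 5. The Hellinger distance.} We conclude by a classical stopping argument (cf.~\cite{JS}). Let $G\in\G$ have mean $\Sigma\xi_0$ and covariance $\Sigma$ on each component. If $Z$ had law $G$, its conditional mean would be $\Sigma_t(\zeta_t+\xi_0)$. Put $\vartheta_t=\Sigma_t(\zeta_t+\xi_0)-a_t$, and let $W$ now be the Brownian motion associated with $(\F_t)$. The law that $(\zeta_s)_{s\le t}$ would have under $G$ has density
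$$L_t=\exp\Big(\int_0^t\vartheta_s\cdot dW_s-\frac12\int_0^t|\vartheta_s|^2\,ds\Big)$$
with respect to its actual law.

Let $\var$ be the left-hand side of~\eqref{step4}, and $\tau$ the first time at which $\int_0^t|\vartheta_s|^2ds$ reaches $1$, so that $\mathbb P(\tau<\infty)\le\var$. Fix $T<\infty$ and set $\ell=\sqrt{L_{T\wedge\tau}}$. By Jensen's inequality, $\E\ell\ge\exp(\E\log\ell)\ge1-\var/4$. As $\E\ell^2\le1$, we get $\E(\ell-1)^2\le\var/2$. Using $\ell\le2+(\ell-1)^2$,
$$\E\sqrt{L_T}\ge\E\ell-\E\big[\ell\,\mathbf 1_{\tau\le T}\big]\ge1-3\var .$$
The squared Hellinger distance between the two laws of the path is thus at most $6\var$. The same bound holds for the two laws of $\zeta_T/T$, which are the convolutions of $\mathrm{Law}(Z)$ and of $G$ with $\N(0,T^{-1}\id)$. Letting $T\to\infty$, we obtain $d(Z)^2\le6\var\lesssim\eta$.
\end{proof}

It remains to select two suitable directions in the frame~\eqref{frame}.

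\begin{proof}[Proof of Theorem~\ref{main}]
Let $\sigma_i=1-c_i$, labelled so that $\sigma=\sigma_1\le\sigma_2\le\sigma_3$. The $\sigma_i$ add up to $1$, so $c_1=\sigma_2+\sigma_3$ and $c_3=\sigma_1+\sigma_2$. By~\eqref{frame},
$$\rho:=(u_1\cdot u_3)^2=\frac{\sigma_1}{\sigma_1+\sigma_2}\cdot\frac{\sigma_3}{\sigma_2+\sigma_3}\le\frac12\qquad\textrm{and}\qquad c_3\,\rho\ge\frac\sigma2 .$$
If $Z$ is regular, we may assume~\eqref{norm} for $u=u_1$, by Lemma~\ref{normal}. Lemma~\ref{identities}(ii) and Proposition~\ref{two} then give
$$\delta(Z)\ge c_3\,(J_{u_1}+J_{u_3})\ge\frac{\sigma}{2C}\,d(Z)^2 .$$
In general, condition $Z=(X,Y)$ on the event $\{|X|\le R,\ |Y|\le R\}$ and let $R\to\infty$. Before normalization, the densities of the conditioned vector and of its marginals increase to the original ones. Since $|g\log g|\le|f\log f|+f$ whenever $0\le g\le f$, all the entropies converge, and so does $d$. This proves~\eqref{ent}.

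We turn to~\eqref{int}, following the duality of~\cite{CC}. By~\eqref{frame}, the Gaussian case reduces to the Lebesgue case on multiplying each $f_i$ by the Gaussian density. By monotone approximation, we may assume that the $f_i$ are bounded with bounded support, and that the integral $\Lambda$ in~\eqref{int} is positive. The vector $Z$ with density $\Lambda^{-1}\prod_if_i(z^{u_i})^{c_i}$ is then regular. If $P_i$ is the law of $Z^{u_i}$ and $D$ is the relative entropy, computing $S(Z)$ gives
$$-\log\Lambda=\delta(Z)+\sum_{i=1}^3c_i\,D(P_i\,\|\,f_i)\ge\kappa\,\sigma\,d(Z)^2+2\sigma\sum_{i=1}^3H^2(P_i,f_i),$$
where we used $D\ge H^2$ and $c_i\ge2\sigma$. For $G\in\G$,
$$H^2(f_i,G^{u_i})\le2H^2(P_i,f_i)+2H^2(\mathrm{Law}(Z),G),$$
and~\eqref{int} follows after decreasing $\kappa$.

For the optimality, let $n=1$ and $u_1=(1,0)$. Take $X\sim\N(0,e^\var)$ and $Y\sim\N(0,1)$ independent. Since $\sum_{i\ne1}c_i(u_i\cdot u_1)^2=\sigma$,
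$$2\,\delta(Z)=\sum_{i=1}^3c_i\log\big(1+(e^\var-1)(u_i\cdot u_1)^2\big)-\var\le\sigma\,(e^\var-1-\var).$$
On the other hand, $d(Z)^2=2-2/\cosh(\var/4)\sim\var^2/16$ as $\var\to0$. Hence~\eqref{ent} requires $\kappa\le4$. In~\eqref{int}, take $f_1\mu_1=\N(0,e^\var)$ and $f_2\mu_1=f_3\mu_1=\N(0,1)$. Then
$$-\log\Lambda=\tfrac12\log\big(\sigma e^{c_1\var}+c_1e^{-\sigma\var}\big)\sim\tfrac14\,c_1\sigma\,\var^2,$$
while the infimum is at least $\frac12H^2(\N(0,e^\var),\N(0,1))\sim\var^2/16$. Again $\kappa\le4$. For $n>1$, we append independent standard Gaussian coordinates. This leaves the deficits unchanged and does not decrease the distances.
\end{proof}

\begin{rem}
As for Shannon's inequality~\cite{CFP}, mixtures show that $d(Z)^2$ cannot be replaced by the relative entropy with respect to the closest Gaussian. If $Z$ has law $(1-\var)\gamma_{2n}+\var\,\N(m,\id)$, then $\delta(Z)\le-\var\log\var-(1-\var)\log(1-\var)$ for all $m$, whereas this relative entropy tends to infinity with $|m|$.
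\end{rem}

In the following sections, $\kappa$ denotes a positive numerical constant, possibly smaller than the one above.

\medskip

\section{Stability of Young's convolution inequality}

In this section the reference measure is the Lebesgue measure. Let $p,q,r>1$ satisfy $\frac1p+\frac1q=1+\frac1r$. We write $t'$ for the conjugate exponent of $t$, and $C_t=\big(t^{1/t}/t'^{\,1/t'}\big)^{1/2}$.

Take $(p_1,p_2,p_3)=(r',p,q)$ and $\lambda_i=(p_ip_i')^{-1/2}$. By~\eqref{frame}, the matrix $\id-(\sqrt{c_ic_j}\,u_i\cdot u_j)_{i,j}$ is a projection of rank one with diagonal entries $1-c_i$. So the signs of the $u_i$ can be chosen in such a way that $\lambda_1u_1=\lambda_2u_2+\lambda_3u_3$. In the variables $x=\lambda_2z^{u_2}$ and $y=\lambda_3z^{u_3}$, and after dilating the three functions, the integral in~\eqref{int} becomes
$$\Big(\frac{C_r}{C_p\,C_q}\Big)^n\iint k(x+y)\,f(x)\,g(y)\,dx\,dy,\qquad\|k\|_{r'}=\|f\|_p=\|g\|_q=1 ;$$
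the constant is computed in~\cite[\S3]{CL}. Dropping the term $i=1$ in the exponential and taking the supremum over $k$, we reach the following statement.

\begin{theo}[Stability of Young's inequality]
Let $n\ge1$ and $\sigma=\min(\frac1{p'},\frac1{q'},\frac1r)$. For all nonnegative functions $f,g$ on $\R^n$ with $\|f\|_p=\|g\|_q=1$,
$$\|f\ast g\|_r\le\Big(\frac{C_p\,C_q}{C_r}\Big)^n\exp\Big(-\kappa\,\sigma\inf_{(f_0,g_0)}\big[\|f^{p/2}-f_0^{p/2}\|_2^2+\|g^{q/2}-g_0^{q/2}\|_2^2\big]\Big).$$
The infimum is over the extremal pairs, for which $f_0^p$ and $g_0^q$ are the densities of $\N(m_1,\frac1{pp'}\Sigma)$ and $\N(m_2,\frac1{qq'}\Sigma)$.
\end{theo}

As noted in~\cite{A}, $\|f^{p/2}-f_0^{p/2}\|_2^2\ge\frac14\|f-f_0\|_p^{\max(2,p)}$. The stability estimate in $L^p$ norms therefore also holds with a dimension-free constant.

\medskip

\section{Stability of Shannon's inequality}

Shannon's inequality corresponds to a corner of the set of exponents, where the deficit $\delta$ and the factor $\sigma$ vanish at the same rate. There is no need to pass to the limit, since Proposition~\ref{two} applies directly.

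\begin{theo}[Stability of Shannon's inequality]
Let $X$ and $Y$ be independent random vectors in $\R^n$ with finite entropy, and let $\lambda\in(0,1)$. Then
\be\label{shannon}
S\big(\sqrt\lambda\,X+\sqrt{1-\lambda}\,Y\big)+\kappa\,\lambda(1-\lambda)\,d(X,Y)^2\le\lambda\,S(X)+(1-\lambda)\,S(Y).
\ee
For each $n$ and each $\lambda$, the inequality fails if $\kappa$ is replaced by a number larger than $4$.
\end{theo}

\begin{proof}
By symmetry we may assume that $\lambda\le\frac12$. Put $u=(1,0)$ and $v=(\sqrt\lambda,\sqrt{1-\lambda})$, so that $(u\cdot v)^2=\lambda$. Suppose first that $Z=(X,Y)$ is regular. The change of variables of Lemma~\ref{normal} preserves independence and does not affect~\eqref{shannon}, so we may assume~\eqref{norm}. By Lemma~\ref{identities}(iii), $J_u=0$ and $J_v=\lambda S(X)+(1-\lambda)S(Y)-S(Z^v)$. Proposition~\ref{two} gives the claim.

In general, $S(Z^v)$ is well defined in $[-\infty,\infty)$ by Jensen's inequality, and there is nothing to prove if it equals $-\infty$. Otherwise we truncate as in the proof of Theorem~\ref{main}, which keeps $X$ and $Y$ independent.

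For $X\sim\N(0,e^\var)$ and $Y\sim\N(0,1)$, the deficit is equivalent to $\lambda(1-\lambda)\var^2/4$ as $\var\to0$, and $d(X,Y)^2\sim\var^2/16$. This gives the last assertion, as before.
\end{proof}

The $L^1$ distance between two densities is at most $2H$. So if the deficit in Shannon's inequality is $\var$, the densities of $X$ and $Y$ are within $C\sqrt{\var/(\lambda(1-\lambda))}$ in $L^1$ of two Gaussian densities with the same covariance, where $C$ is numerical. This makes the stability result of~\cite{EGK} quantitative and uniform in the dimension.

The same reasoning quantifies the Kac-Bernstein characterization of Gaussian laws (see~\cite{MK} for earlier estimates, based on characteristic functions). Let $v=(\cos\theta,\sin\theta)$. For every $Z=(X,Y)$ such that $Z$, $X$, $Y$, $Z^v$ and $Z^{\bar v}$ have finite entropy,
$$I(X;Y)+I\big(\cos(\theta)X+\sin(\theta)Y\,;\,-\sin(\theta)X+\cos(\theta)Y\big)\ge\kappa\,\sin^2(2\theta)\,d(Z)^2 .$$
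Indeed, for regular $Z$, Lemma~\ref{identities}(ii) applied to two orthonormal bases shows that the left-hand side equals $J_u+J_{\bar u}+J_v+J_{\bar v}$, with $u=(1,0)$. One of $v$ and $\bar v$ has a squared scalar product with $u$ equal to $\min(\cos^2\theta,\sin^2\theta)$, which lies between $\frac14\sin^2(2\theta)$ and $\frac12$. We conclude by Lemma~\ref{normal}, Proposition~\ref{two} and truncation.

\medskip

\section{Stability of hypercontractivity and of the logarithmic Sobolev inequality}

We now take $\mu_n=\gamma_n$. Let $1<p<q$, define $\theta\in(0,\frac\pi2)$ by $\cos^2\theta=\frac{p-1}{q-1}$, and let
$$P_\theta f(x)=\int f\big(\cos(\theta)x+\sin(\theta)y\big)\,d\gamma_n(y).$$
As in~\cite[\S5]{CL}, we choose $p_1=q'$, $p_2=p$ and $\frac1{p_3}=\frac1{p'}+\frac1q$. We may then take $u_1=(1,0)$ and $u_2=(\cos\theta,\sin\theta)$.

Let $f\ge0$ with $\|f\|_{L^p(\gamma_n)}=1$, and apply~\eqref{int} with $f_2=f^p$ and $f_3=1$. The third function forces the covariance to be close to the identity. Indeed, if $G^{u_2}=\N(m,\Sigma)$, then $G^{u_3}$ has covariance $\Sigma$ too. The Hellinger distance between Gaussian laws with given covariances is smallest when the means agree, so $H(G^{u_2},\N(m,\id))\le H(G^{u_3},\gamma_n)$. Consequently
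$$H^2\big(f^p\gamma_n,\N(m,\id)\big)\le2H^2(f^p\gamma_n,G^{u_2})+2H^2(\gamma_n,G^{u_3}).$$
Taking the supremum over $f_1$ gives the following.

\begin{prop}[Stability of hypercontractivity]
Let $n\ge1$ and $\sigma=\min(\frac1q,\frac1{p'},\frac1p-\frac1q)$. For every $f\ge0$ with $\|f\|_{L^p(\gamma_n)}=1$,
$$\|P_\theta f\|_{L^q(\gamma_n)}\le\exp\Big(-\kappa\,\sigma\inf_{m\in\R^n}\int\big(f^{p/2}-e^{m\cdot x/2-|m|^2/4}\big)^2\,d\gamma_n\Big).$$
\end{prop}

The factor $\sigma$ is large enough to survive Gross's differentiation~\cite{G}. Take $p=2$, $\cos\theta=e^{-t}$ and $q=1+e^{2t}$, so that $\sigma\sim t/2$ as $t\to0$. For smooth positive $f$ with $\int f^2d\gamma_n=1$, bounded away from zero and with bounded derivatives, the first order in $t$ reads
$$\int|\nabla f|^2\,d\gamma_n-\frac12\int f^2\log f^2\,d\gamma_n\ge\frac\kappa2\,\inf_{m\in\R^n}\int\big(f-e^{m\cdot x/2-|m|^2/4}\big)^2\,d\gamma_n .$$
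For nonnegative functions, and up to the value of the constant, this is the dimension-free stability of the logarithmic Sobolev inequality proved by Dolbeault, Esteban, Figalli, Frank and Loss~\cite{DEFFL}. It thus appears as a boundary case of Theorem~\ref{main}.

\bigskip

\end{document}
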